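# Detecting three collinear points in subquadratic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic real-RAM algorithm that decides in o(n²) time whether n points in the plane include three collinear points. This is the first asymptotic improvement on the O(n²) bound of the 1980s. No subquadratic bound was known even for bounded-degree algebraic decision trees. It follows that affine degeneracy in ℝ^d can be tested in o(n^d) time. We also show that algebraic 3SUM can be solved in expected time O(n^{2−δ}).

## 1. Introduction

*General position testing* (GPT) asks whether a set of n points in ℝ² contains three collinear points. It is one of the original 3SUM-hard problems [GO]. For a fixed real polynomial F, *3POL* asks whether F(a,b,c)=0 has a solution in A×B×C, given three sets of n reals. Barba, Cardinal, Iacono, Langerman, Ooms and Solomon [BC+] studied 3POL as a first step towards "the major open question of whether GPT can be solved in subquadratic time."

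### Previous results

- GPT can be solved in O(n²) time [CGL, EOS], and affine degeneracy in ℝ^d in O(n^d) time [EOS]. These bounds are optimal for algorithms that use only orientation tests [ES].
- Subquadratic bounds were known for restricted inputs: points on few curves [BC+], two of three point sets on curves [AES], and families of disjoint segments [Ch, AB+]. Cardinal and Sharir [CS] note that no subquadratic algorithm is known for general inputs, even in the algebraic decision tree model.
- Real 3SUM can now be solved in O(n^{2−δ}) time [AV, CIMY]. This gives no algorithm for GPT, since the reduction goes the other way. See also [Fi].
- The best bound we know for 3POL is Chan's O(n²(log log n)^{O(1)}/log² n) [Ch].

### New results

Our real RAM has only the four arithmetic operations and comparisons.

**Theorem 1.** GPT can be solved deterministically in o(n²) time on the real RAM. It also has algebraic decision trees of depth o(n²) in which both the degree of each test and the number of points it involves are bounded by an absolute constant.

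**Corollary 2.** For fixed d≥2, one can decide in o(n^d) time whether d+1 of n given points in ℝ^d lie on a hyperplane.

**Theorem 3.** For every fixed F there is δ>0 such that 3POL has a Las Vegas real-RAM algorithm with expected time O(n^{2−δ}).

Theorem 1 is the main result. Its proof uses the ergodic theorem and Hilbert's basis theorem, and we obtain no explicit rate in the o(n²). In particular, we do not claim O(n^{2−δ}) for GPT. Theorem 3 is proved independently in Section 8, using the matrix algorithm of [AV].

### Outline

It suffices to show that every simple line arrangement has a *certificate* of size o(n²). We place the vertices of the arrangement on an integer grid and pass to a limit in which almost every line has an asymptotic heading.

If there are finitely many headings, lines travel in bundles, and a form of Fredman's trick applies. If there are infinitely many, we show that finitely many lines generate all the others through any suitable set of triples of positive density. The ascending chain condition then forces almost every relevant determinant into the ideal generated by smaller ones. Its sign can therefore be inferred without evaluating it.

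Inferring signs after sorting by magnitude is an idea of Kane, Lovett and Moran [KLM] for linear forms. The passage from certificates to algorithms follows Fredman [Fr], Chan and Zheng [CZ], and Chan, Cheng and Zheng [CCZ].

## 2. From certificates to algorithms

Dualize the point (s,t) to the line y=sx+t, represented by the vector (s,−1,t). Write [a,b,c] for the determinant of three such vectors. Three lines with distinct slopes are concurrent exactly when [a,b,c]=0. An arrangement is *simple* if its slopes are distinct and no three lines are concurrent.

A *test* is the sign of an integer polynomial of degree at most D₀ in the coordinates of at most D₀ lines. Here D₀ is a sufficiently large absolute constant. The *height* of a test is the largest absolute value of its coefficients. A set of tests *certifies* a statement about an input if the statement holds for every real input on which those tests have the same outcomes.

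**Theorem 4.** For every ε>0 there are M and n₀ with the following property. In every simple arrangement of n≥n₀ lines, the signs of all [a,b,c] can be certified by at most εn² tests of height at most M.

We prove Theorem 4 in Sections 3–7.

**Proof of Theorem 1.** We may assume that the slopes are distinct. Indeed, we can apply the shear s↦s+ηt with a symbolic infinitesimal η>0. Each test then becomes O(1) tests on the coefficients of a polynomial in η.

*Subproblems.* For 1≤r≤n, Chazelle's hierarchical cutting [Cz] divides the plane into O(r²) cells, each with its interior crossed by at most n/r lines. The cells and their lists of crossing lines are computed in O(nr) time. We use the standard version with vertical trapezoids (see, e.g., [W]), in which each cell is defined by O(1) input lines.

While descending the hierarchy, list the lines meeting each *closed* cell. A line that meets a cell but not its interior contains a corner or a side. So either each list gains at most ten lines, or we find three concurrent lines and stop.

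Thus, for 20≤g≤n, in O(n²/g) time we reduce the problem to O(n²/g²) subsets of at most g lines each.

*Decision trees.* Fix ε and take M from Theorem 4. Choose a sufficiently large constant g≥1/ε. Then every instance with at most g lines has a certificate for its answer with at most εg² tests of height at most M. For a yes-instance, one test suffices.

There are n^{O(1)} tests of height at most M on n lines. They realize 2^{O(n log n)} sign vectors on ℝ^{2n} [PR]. Maintain the set Σ of those vectors that come from inputs with distinct slopes and agree with all outcomes so far.

Process the subsets one at a time. The *type* of a subset is the restriction of a sign vector to the tests within that subset. Guess its most frequent type in Σ. That type contains a certificate of size at most εg², and we run those tests.

If all outcomes match, the subset is solved. Otherwise, run all O_{g,M}(1) tests within the subset. This solves it, and at least halves |Σ|, because the true type differs from a most frequent one. Hence there are O(n log n) wrong guesses, and the total depth is

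O(εn²) + O_{g,M}(n log n).

The first implied constant is absolute. Since ε is arbitrary, the optimal depth is o(n²).

*A uniform algorithm.* Whether a given tree is correct is decidable, by Tarski's theorem. Spend n steps enumerating and checking pairs consisting of an integer g≥20 and trees for all input sizes up to g. Keep the verified pair that minimizes (T+g)/g², where T is its maximum depth. If none is found, use the quadratic algorithm.

This minimum tends to 0 as n→∞. Apply the subproblem reduction and solve each subset with the stored trees. Each test takes O(1) time, so the total time is O(n+n²(T+g)/g²)=o(n²). ∎

**Proof of Corollary 2.** Lift the points to vectors in ℝ^{d+1}. For each set of d−2 vectors, check independence and project the other vectors to the three-dimensional quotient. A zero image gives a degeneracy.

Otherwise, normalize the images by a functional (1,η,η²) that vanishes on none of them. Root bounds give such an η in linear time. We obtain points in an affine plane. Look for equal points by sorting, and then apply Theorem 1. There are O(n^{d−2}) such instances. ∎

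## 3. The level grid and its limit

Theorem 4 follows from the next statement.

**Proposition 5.** For all ε>0 and r≥2 there are M and n₀ with the following property. Take a simple arrangement of n≥n₀ lines. Let A be a set of lines consecutive in slope order, let B be the remaining lines, and suppose |A|,|B|≥n/(2r). Consider the triples (a,b,b′) in which a∈A and b,b′ cross a consecutively among the lines of B. Their signs can be certified by εn² tests of height at most M.

To deduce Theorem 4, certify the slope order and split the lines into r consecutive classes of nearly equal size. Given the slope order, the sign of [a,b,c] is equivalent to the order of the crossings of b and c along a. So it suffices to treat consecutive crossings.

At most 2n⌈n/r⌉ consecutive pairs involve a line from a's own class, and we test these directly. For the others, apply Proposition 5 to each class with parameter ε/(2r). Taking r large proves Theorem 4.

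### 3.1 The grid

For the analysis only, rotate the plane so that every slope in A is smaller than every slope in B. The i-th *level* of A is the graph of the i-th smallest of its linear functions, and likewise for B.

Level i of A and level j of B cross exactly once, since their difference is strictly monotone and unbounded in both directions. This identifies the A–B vertices with the grid {1,…,|A|}×{1,…,|B|}. For z=(i,j), write P(z) for the vertex and a(z), b(z) for its two lines. We call i the column and j the row.

The same monotonicity gives two facts.

- **(G1)** Each A-line has exactly one grid point in each row. Each B-line has exactly one in each column. The vertices occur along the line in the order of these indices. Along a B-line, the column increases from left to right.
- **(G2)** P(i,j) lies above an A-line exactly when i exceeds that line's column in row j. It lies above a B-line exactly when j exceeds that line's row in column i.

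Let σ₁z be the grid point of a(z) in the next row. Let σ₂z be the grid point of b(z) in the next column. We wrap around at the boundary, so both maps are permutations. Put

b′(z)=b(σ₁z),  σ₃=σ₁⁻¹σ₂σ₁,  f_z=[a(z),b(z),b′(z)].

The maps σ₁, σ₂, σ₃ preserve a, b, b′ respectively. We must certify the signs of all f_z.

An A-line changes column only by crossing other A-lines, and similarly for B-lines and rows. Hence

**(G3)** Σ_z |σ_i z−z| = O(n²) for i=1,2,3.

### 3.2 The limit

Suppose Proposition 5 fails for some ε and r. For each M, choose a counterexample for height M with at least M lines. Take a nonprincipal ultraproduct of these counterexamples.

The lines now have hyperreal coordinates. A hyperreal is *finite* if its absolute value is bounded by a real number. It then has a real standard part, denoted st. All auxiliary parameters below are ordinary real numbers.

Let Ω be the ultraproduct of the grids, with its Loeb probability measure μ [L]. Cyclic translations by ℤ² and the maps σ_i preserve μ. By (G3), the displacements σ_i z−z are almost everywhere finite, and they are integrable.

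Call z+ℤ² a *galaxy*, and call a σ_i-orbit a *track*. Galaxies are countable, so a property that holds almost everywhere holds at every point of almost every galaxy. We discard null sets of galaxies without further comment. In particular, tracks stay within their galaxies.

When working in one galaxy, we choose an origin, identify the galaxy with ℤ², and write Q_L=[−L,L]²∩ℤ². The *lines of the galaxy* are the lines through its vertices.

By Birkhoff's ergodic theorem, each track has a *velocity*

v_i(z) = lim_{k→±∞} (σ_i^k z−z)/k.

The vector v₁ has the form (∗,1), and v₂ has the form (1,κ). Also v₃(z)=v₂(σ₁z), because σ₁σ₃^k=σ₂^kσ₁ and an integrable function is o(k) along almost every orbit. The direction of a line's velocity is its *heading*. We identify the heading of a B-line with the number κ.

We use two further consequences of the pointwise ergodic theorems for ℤ and ℤ².

- **(E1)** A measurable set has a density along each track and each column, the same in both directions. The density is positive if the track or column meets the set.
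- **(E2)** Suppose measurable sets E_m increase to a set of full measure. Then the density of the complement of E_m tends to 0 as m→∞. This holds along each track, along each column, and for density in the squares Q_L.

Let R(η,h) be the set of z such that

|σ_i^k z−z−kv_i(z)| ≤ ηh′ for all h′≥h, all |k|≤h′/η, and i=1,2,3.

For fixed η>0, these sets increase to a set of full measure as h→∞.

**Lemma 6.** (a) The lines a(z) and b(z) have different headings. (b) Two B-lines of a galaxy with the same heading have the same order in every column.

*Proof.* For (a), let E be the set of violating points. Call a(z) the *carrier* of z and b(z) its *partner*, and put e=0.

For (b), fix an integer e≠0. The carrier is b(z) and the partner is b(z+(0,e)). Let E consist of the points where these two lines have the same heading and change order in the next column.

In both cases, different points of E on one carrier have different partners, since two lines cross only once. If E is not null, it has density λ>0 along some carrier. Fix a point z₀ on that carrier, and fix a small η>0.

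For large h, at least λh/2 of the next h points z on the carrier satisfy both z∈E and z,z+(0,e)∈R(η,h). Follow their partners back to the column of z₀. They have the carrier's heading, so they arrive within O(ηh) of z₀, where the constant depends only on the carrier. Only O(ηh) B-lines can do so. This is a contradiction for small η. ∎

The rest of the proof establishes the following.

**Local claim.** For almost every origin, the signs of f_z for z∈Q_L can be certified by o(L²) tests as L→∞.

This claim gives the required contradiction. Call z *cheap* if z+Q_L has a certificate with at most (ε/4)|Q_L| tests of height at most M. By countable additivity, we can fix L and then M so that the cheap points have measure greater than 1−ε/4.

The validity of a fixed finite certificate is a first-order statement over the reals. So the same proportion of points is cheap in infinitely many of our finite grids. Tile such a grid by translates of Q_L, choosing the best offset. Use the certificates on tiles with cheap centers, and test all remaining f_z directly. This takes at most εn²/2+O(Ln) tests of height at most M, contrary to the choice of counterexamples.

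## 4. Lines that travel together

We first give a certificate version of simplicial point location, in the style of Meiser [Me]. In the next lemma D≤27, and every vector has entries that are integer polynomials of degree at most 3 in at most three lines.

**Lemma 7.**

(a) Given u₁,…,u_t∈ℝ^D, call the D×D determinants formed from these vectors and the unit vectors *basic*. Once their signs are certified, D+1 further tests certify all signs ⟨u_i,w⟩ for any one vector w.

(b) Given N vectors u and N vectors w, all signs ⟨u,w⟩ can be certified by o(N²) tests.

*Proof.* (a) The hyperplanes normal to the u_i and to the unit vectors divide ℝ^D into relatively open pointed cones. By Carathéodory's theorem, w is a positive combination of linearly independent extreme rays r_j of the closure of its cone. Up to sign, each r_j can be taken to be the generalized cross product of D−1 of the normals.

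Extend the r_j to a basis using unit vectors. Test the determinant of this basis and the D numerators in Cramer's rule. These tests certify that w is a positive combination of the r_j. The basic signs determine the sign of each ⟨u_i,r_j⟩. For fixed i, the nonzero ones among these signs agree, so they determine the sign of ⟨u_i,w⟩.

(b) Split the vectors u into groups of size t=⌈N^{1/D}⌉. Part (a) uses O(Nt^{D−1}+N²/t) tests. ∎

Fix an integer t≥1 and write z_k=σ₁^k z. Call z *s-tame* if, for 0≤k≤t,

|z_k−z|≤s, and |σ_i^m z_k−z_k|≤s|m| for all m∈ℤ and i=1,2.

Almost every point is s-tame for some s. By (E2), the density of points that are not s-tame tends to 0 as s→∞.

The *window* at z consists of the points z₀,…,z_{t−1} and the lines of their triples. Consider the windows at s-tame points of Q_L.

- **(T1)** They contain O_s(L) lines in total. Indeed, each such line meets row 0 or column 0 within distance O_s(L) of the origin.
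- **(T2)** They contain O_s(L) distinct tuples of at most three B-lines that share both a heading and a window.

To see (T2), note that the B-lines with a given heading are linearly ordered, by Lemma 6(b). Lines in one window meet a common column within distance O(s²) of each other. They are therefore within O(s²) places of each other in that order. Now apply (T1).

**Lemma 8.**

(a) The signs f_z, for those z∈Q_L where b(z) and b′(z) have the same heading, can be certified by o(L²) tests.

(b) The local claim holds in galaxies with finitely many B-headings.

*Proof.* (a) Take t=1 and write f_z=⟨a,b×b′⟩. By (T1) and (T2), the tame points involve O_s(L) vectors on each side. Apply Lemma 7(b) to them and test the other points directly. Since s can be arbitrarily large, the cost is o(L²).

(b) Suppose there are k headings, and fix t. The windows starting in rows divisible by t partition the galaxy. For large s, and then large L, the tame windows contained in Q_L cover all but |Q_L|/t of its points. Test the uncovered points directly.

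Within a tame window, group the points by the pair of headings of b and b′. Apply Lemma 7(a) to each group, with the vectors u=b×b′ and with w=a. Apart from the basic determinants, this costs O(k²L²/t) tests.

A basic determinant has the form

det(b₁×b₁′, b₂×b₂′, b₃×b₃′),

possibly with some columns replaced by unit vectors. It is one of finitely many bilinear forms in b₁⊗b₂⊗b₃ and b₁′⊗b₂′⊗b₃′, with factors omitted where unit vectors occur. The lines within each tensor share a heading. By (T2), there are O_s(L) tensors on each side. So Lemma 7(b) certifies all basic determinants with o(L²) tests.

The total is O(k²L²/t)+o(L²), and t is arbitrary. ∎

## 5. Infinitely many headings force bounded geometry

A *frame* is a system of affine coordinates in which three lines of the galaxy, with distinct headings, bound the unit triangle.

**Lemma 9.** A galaxy with infinitely many B-headings has a frame in which:

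1. Every vertex P(z) is finite.
2. Lines with different headings have nonparallel standard parts.
3. On each line, only finitely many vertices P(z) have any given standard part.

*Proof.* Throughout, h runs over the powers of two.

**Step 1: limits of lines.** A sequence ℓ_h of galaxy lines *realizes* a line Λ⊂ℝ² if two conditions hold. The headings converge to the direction of Λ, and the grid paths, scaled by 1/h, converge locally uniformly to Λ. A constant sequence realizes a line through the origin.

If κ is a B-heading of the galaxy, then every line y=κx+y₀ can be realized. To see this, take a small rational interval around κ. By (G1) and (E1), the points whose B-heading lies in that interval have positive density in column 0. By (E2), this remains true after intersecting with R(η,m), for large m. So for all large h, one of these points lies within ηh of (0,hy₀). Choose its B-line, and let η and the interval shrink slowly as h grows.

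A point on ℓ_h *tends to* p∈Λ if it lies between two consecutive grid vertices whose scaled grid positions tend to p. By (G1) and (G2), for large h:

- Points tending to distinct limits on Λ occur on ℓ_h in the same order as their limits.
- A point tending to p∉Λ′ lies on the corresponding side of a line ℓ′_h realizing Λ′.
- If Λ and Λ′ cross at p, then ℓ_h∩ℓ′_h tends to p on both lines.

In particular, if one triangle lies in the interior of another, their realizations are eventually nested.

**Step 2: five headings.** Among B-lines, a larger heading implies a larger actual slope. Indeed, the line with the larger heading passes from below the other line to above it as the column increases.

Choose 24 B-lines with increasing headings, and divide them into six consecutive groups of four. Each group spans an interval of actual slopes. Let J be the shortest of these six disjoint intervals. At least three of the others are not adjacent to J, so each of those is at distance at least |J| from J.

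From each of three such groups choose one of the two middle headings, and call these three headings *outer*. Let κ₃ and κ₄ be the two middle headings of the group of J. Lines realizing any of these five headings eventually have their slopes in the corresponding interval.

**Step 3: lengths.** Let two lines with slopes u₁ and u₂ meet at a point O. Project from the first line to the second along slope u₃, and back along slope u₄. This multiplies signed distance from O by

χ(u) = (u₃−u₁)(u₄−u₂) / ((u₄−u₁)(u₃−u₂)).

Let κ₁ and κ₂ be distinct outer headings. Then χ(κ) is positive and different from 1. By exchanging κ₃ and κ₄ if necessary, assume χ(κ)>1. On the other hand, by Step 2, the actual slopes s_i of lines realizing these headings eventually satisfy 0<χ(s)≤4.

Let ℓ_h realize a line Λ with heading κ₁. Let P_h, Q_h, R_h on ℓ_h tend to distinct points p, q, r, in that order. We claim that

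|pr| < χ(κ)|pq| implies |P_hR_h| ≤ 4|P_hQ_h| for large h. (1)

Choose o and q′ strictly between p and q, with o close to p and q′ close to q. Draw Λ₂ through o with heading κ₂. Project q′ along κ₃ to a point w∈Λ₂. Choose w′ strictly between o and w, close to w, and project it along κ₄ to r′∈Λ. If these choices are close enough, r′ lies beyond r.

Realize the three auxiliary lines. Step 1 preserves all the stated orders, so

|P_hR_h| ≤ |P_hO_h|+|O_hR′_h| ≤ |P_hO_h|+4|O_hQ′_h| ≤ 4|P_hQ_h|.

This proves (1). Iterating it through finitely many intermediate points gives |P_hR_h|≤C|P_hQ_h| for any distinct p, q, r in that order. Here C is a real constant independent of h.

**Step 4: areas.** Take two positively homothetic triangles whose sides have the three outer headings, one triangle in the interior of the other. Pass from the smaller to the larger by moving one side at a time. Each move keeps one corner and the two lines through it. By Step 3, it lengthens the two sides at that corner by bounded factors. Hence the areas of the realizations differ by a bounded factor.

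**Step 5: the frame.** Fix such a triangle T with the origin in its interior, and a realization T_h. Then T_{2h} realizes 2T. So there are h₀ and a real constant C such that, for h≥h₀,

T_h⊂T_{2h} and area(T_{2h})≤C·area(T_h).

Take h₀ large enough that the sides of T_{h₀} have distinct headings, and use this triangle as the frame. Each T_h with h≥h₀ contains the unit triangle and has finite area. Its corners are therefore finite. Every P(z) lies in some T_h, which proves assertion 1.

Now let S_h realize any nondegenerate triangle S. The triangle S contains a small positive homothet of T in its interior, and lies in the interior of some 2^kT. By Step 4, for large h, S_h has finite corners and non-infinitesimal area. Its standard part is thus a nondegenerate triangle.

Take two sides of S_h to be fixed galaxy lines with different headings. Let the third realize a line that misses the origin and has another B-heading. This proves assertion 2.

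Finally, take the fixed sides to be a(z) and b(z), and place the third side on either side of the origin. In each direction along these two lines, we get a corner at non-infinitesimal distance from P(z). Only finitely many grid vertices precede that corner. This proves assertion 3. ∎

The corners of a frame lie between grid vertices. Hence any two frames satisfying assertion 1 differ by an affine map that is finite and has a finite inverse. The standard parts of the lines therefore form a real configuration that is well defined up to a real affine map.

## 6. Finitely many tracks generate the others

Let E⊂Ω be measurable, and call a track *active* if it meets E. The *closure* of a set of tracks is obtained by repeating the following rule:

> Add a track if it contains three points of E whose other two tracks are already present.

**Lemma 10.** Suppose there are λ,θ,V>0 such that, at every point of E:

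- the three velocities have length at most V;
- the three headings make pairwise angles at least θ;
- E has density at least λ along each of the three tracks.

Suppose also that two distinct tracks share at most one point of E. Then, in almost every galaxy, the closure of some finite set of active tracks contains all active tracks.

*Proof.* Choose 0<c≤1/3 with (1+c)cos θ+2c≤1, and put δ=λc/(4V). Recall that every velocity has length at least 1.

Let G_h consist of the points z∈R(δ,h) that satisfy the following counting condition. For every h′≥h, every i, and every interval I of integers in [−h′/δ,h′/δ], the number of k∈I with σ_i^k z∈E is within δh′ of |I| times the density of E on that track.

These sets increase to a set of full measure. By (E2), only o(h²) points within distance 2h of the origin lie outside G_h.

Let U(h) be the finite set of tracks that contain a point p∈E∩G_h such that

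|p|≤2h and dist(0, p+ℝv)≤h,

where v is the velocity of the track. Put h′=(1+c)h. We claim that, for all sufficiently large h and every closed set X of tracks,

|U(h)∖X|≤δh implies |U(h′)∖X|≤δh′. (2)

Take a track in U(h′), with witness p and velocity v. Let q be the point of p+ℝv nearest the origin, so |q|≤h′.

The integers k with |p+kv−q|≤ch form an interval with at least 2ch/V−1 elements. They all satisfy |k|≤3h′. Since p∈G_{h′}, at least 4δh of the corresponding points w of the track belong to E. Each of them satisfies

|w−q| ≤ ch+δh′ ≤ 2ch, and hence |w|≤2h.

A line through w at angle at least θ to v passes within

|q|cos θ+|w−q| ≤ h

of the origin. Thus, if w∈G_h, both other tracks through w belong to U(h).

Call our track *exceptional* if more than δh of these points w lie outside G_h. Each point is on three tracks, so there are o(h) exceptional tracks.

On a nonexceptional track, discard the points outside G_h. Also discard the points that lie on another track from U(h)∖X. Each such track accounts for at most one point, so at least 2δh≥3 points remain. The track therefore belongs to X. This proves (2).

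Let X be the closure of U(h₀), for large h₀. By (2), |U(h)∖X|≤δh whenever h=(1+c)^k h₀.

Finally, fix any active track. By (E2), for large h it has at least 4δh points of E∩G_h within distance h of the origin. The other tracks through these points lie in U(h). At most δh of the points involve another track outside X. So the fixed track belongs to X. ∎

## 7. Almost every remaining determinant is redundant

Call z *transverse* if its galaxy has infinitely many B-headings and b(z), b′(z) have different headings. By Lemma 8, only transverse points remain to be treated. By Lemma 6(a), applied at z and at σ₁z, the three lines of a transverse point have pairwise different headings.

Order Ω by the area of the triangle bounded by a(z), b(z), b′(z), breaking ties lexicographically. Denote this order by ≺. It is unchanged by affine changes of coordinates.

In a frame from Lemma 9, write each galaxy line as Y=pX+q or X=pY+q, with |p|≤1. Both p and q are finite. Introduce two variables for each line, corresponding to p and q.

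Let 𝒪 be the local ring of real rational functions in these variables whose denominators do not vanish at the standard parts. Let F_z∈𝒪 be the determinant of the coefficient vectors of the three lines at z. These vectors have the form (p,−1,q) or (−1,p,q).

Call a transverse point z *redundant* if F_z belongs to the ideal

( F_y : y is a transverse point of the same galaxy and y≺z ) ⊂ 𝒪.

A different choice of frame or of line equations induces an isomorphism of local rings that multiplies each F_z by a unit. So redundancy does not depend on these choices. It is also measurable, being a countable union of semialgebraic conditions on standard parts.

**Lemma 11.** Almost every transverse point is redundant.

*Proof.* Suppose not. We first find a set of nonredundant points to which Lemma 10 applies.

Call z′≠z a *companion* of a transverse point z in any of these cases:

- z and z′ share two tracks;
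- they share their first or second track, and st P(z′)=st P(z);
- they share their third track, and st P(σ₁z′)=st P(σ₁z).

Tracks with different headings meet only finitely often. Together with Lemma 9(3), this shows that z has finitely many companions.

By countable additivity, some positive-measure set of nonredundant transverse points has uniform bounds V and θ as in Lemma 10, and a uniform bound on the distance to companions. Restrict it to one residue class modulo a large integer in each grid coordinate. We obtain a set E₀ of positive measure in which no point is a companion of another.

Put λ=μ(E₀)/6. Obtain E_{k+1} from E_k by deleting all points on tracks where E_k has density less than λ.

For fixed i, let W_k be the union of the σ_i-tracks whose density first falls below λ at stage k. The sets W_k are disjoint and σ_i-invariant, and μ(E_k∩W_k)≤λμ(W_k). Summing over k and i shows that the total measure deleted is at most 3λ.

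Hence E=⋂E_k has positive measure. Densities are conditional expectations, so they converge along this decreasing sequence. Thus E has density at least λ on its active tracks, and Lemma 10 applies.

In almost every galaxy, E has no ≺-largest point. Indeed, the set of such largest points has pairwise disjoint ℤ²-translates, so it is null. Fix a galaxy that meets E, has no largest point of E, and satisfies Lemma 10.

Every F_z with z∈E in this galaxy vanishes at the standard parts. Otherwise it would be a unit, and every later point of E would be redundant. So the three standard lines at z are concurrent, at the point st P(z)=st P(σ₁z). By Lemma 9(2), they are pairwise nonparallel.

Choose finite sets X₀⊂X₁⊂… that exhaust the active tracks, each built from X₀ by the closure rule. Let 𝒪_k be the local ring in the variables of the lines of X_k. Let Z_k be the finite set of points of E whose three tracks belong to X_k.

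After passing to a subsequence that keeps X₀, we may assume that, for k≥1, the set Z_k has a largest point z_k and that z₁≺z₂≺…. Put

I_k = ( F_z : z∈Z_k∖{z_k} ) ⊂ 𝒪_k.

We claim that the map

𝒪₀ → 𝒪_k/I_k is surjective. (3)

Consider a track added in the construction of X_k. It has three supporting points, so two of them, z and z′, differ from z_k. The equations F_z=F_{z′}=0 are linear in the two coordinates of its line. They say that this line passes through two intersection points of earlier lines.

The standard parts of these two points are distinct, since z and z′ are not companions. Both lie on the standard part of the new line. For a line written as Y=pX+q they therefore have different X-coordinates, and symmetrically for the other form. Hence the determinant of the linear system is a unit.

Modulo I_k, Cramer's rule now expresses the new coordinates in terms of earlier ones. By induction, every coordinate lies in the image of 𝒪₀. An element of 𝒪₀ whose image is a unit is itself a unit, so the image also contains the required inverses. This proves (3).

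Let K_k be the kernel of the map in (3). Since I_k⊂I_{k+1}, we have K_k⊂K_{k+1}. By (3), choose u∈𝒪₀ with u≡F_{z_k} modulo I_k.

Since F_{z_k}∈I_{k+1}, we have u∈K_{k+1}. Since z_k is not redundant, F_{z_k}∉I_k, and so u∉K_k. Thus

K₁ ⊊ K₂ ⊊ K₃ ⊊ ….

But 𝒪₀ is a localization of a polynomial ring in finitely many variables, so it is Noetherian. This is a contradiction. ∎

It remains to turn ideal membership into tests.

**Lemma 12.** The signs f_z at the transverse points of Q_L can be certified by o(L²) tests.

*Proof.* Fix δ>0. Let S be the set of s-tame transverse points of Q_L, with t=1. Let K⊂S consist of those z for which F_z is not in the ideal generated by the earlier points of S.

Ideal membership uses finitely many generators. By Lemma 11, for almost every transverse z and all large s, the point z is s-tame and its redundancy is witnessed by s-tame points within distance s. By (E2), we can therefore fix s so that, for all large L,

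|K| + #{transverse points of Q_L∖S} ≤ δL².

Test the transverse points outside S directly. By (T1), the points of S involve only O_s(L) lines.

Write F̂_z for the value of F_z at the actual hyperreal coordinates. It is nonzero, since the arrangement is simple. In our frame, the triangle at z has area

F̂_z² / (2|Δ₁Δ₂Δ₃|),

where the Δ_i are the pairwise determinants of the normals of its three lines. These determinants are finite, and by Lemma 9(2) they are not infinitesimal. Consequently,

y≺z implies that F̂_y/F̂_z is finite. (4)

List K as y₁≺…≺y_m, and put u_j=F̂_{y_j}/F̂_{y_{j+1}}. These ratios are finite by (4).

Take z∈S∖K. By induction along ≺, the polynomial F_z lies in the ideal generated by the points of K that precede it. Let y_k be the last such point, and write F_z=Σ_{j≤k}H_jF_{y_j} with H_j∈𝒪. By substituting standard values for any other variables, we may assume that the H_j involve only lines of S. Then

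F̂_z/F̂_{y_k} = Σ_{j≤k} H_j(p,q)·u_j u_{j+1}⋯u_{k−1} =: Ψ_z(p,q,u). (5)

The real rational function Ψ_z is continuous at st(p,q,u). Its value there is nonzero, because the reciprocal of the left side is finite by (4).

There are finitely many z. So there is an open box with rational endpoints around st(p,q,u) on which all the H_j are defined and each Ψ_z has a constant nonzero sign. The actual values (p,q,u) lie in this box.

Our certificate verifies:

- that every p, q and u_j lies in its interval;
- the sign of every F̂_y with y∈K;
- the signs of the determinants defining the frame, and of the factors normalizing the line equations.

On any real input that passes these checks, (5) determines the sign of F_z for every z∈S. The last item converts this into the sign of f_z.

Each quantity checked is a rational function of absolutely bounded degree in the three frame lines and at most six others. Checking it takes O(1) tests on numerators and denominators. The functions H_j are used only in the proof of correctness and are never evaluated.

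The total is O(δL²)+O_s(L), and δ is arbitrary. ∎

Lemmas 8 and 12 prove the local claim. This completes the proofs of Proposition 5, Theorem 4 and Theorem 1.

## 8. Truly subquadratic 3POL

We combine the grid of [BC+] with the rank-counting idea that Chan, Vassilevska Williams and Xu used for real 3SUM [CVX]. We need two tools.

**Thin matrix products** [AV, Theorem 3]. For every q>0 there is γ>0 with the following property. An n×D and a D×n integer matrix, with D≤n^{0.1} and polynomially bounded entries, can be preprocessed in O(n²/D^γ) time. Any entry of their product can then be computed in O(D^q) time.

**Lemma 13.** For each fixed semialgebraic predicate on ℝ²×ℝ² there is an integer d with the following property. Given n row points, n column points and r≤√n, the 0/1 matrix of the predicate can be written as XY+Z. Here X and Y are 0/1 matrices with inner dimension O(r). They and the nonzero entries of Z can be computed in O(n²/r^{1/d}) time.

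*Proof.* Linearize the predicate in a fixed dimension d≥2. Each column then defines O(1) hyperplanes. Matoušek's partition theorem [Ma] divides the rows, in O(n log n) time, into O(r) classes of size O(n/r). Each class lies in a relatively open simplex, and any hyperplane crosses O(r^{1−1/d}) of these simplices.

Let X record class membership. If no hyperplane of a column crosses the simplex of a class, the predicate is constant on that class, and we record its value in Y. Otherwise, put 0 in Y and compute those entries directly into Z. ∎

**Proof of Theorem 3.** Sort A and B. Any fixed semialgebraic predicate can be evaluated in O(1) time by quantifier elimination. For given a and c, binary search therefore tests in O(log n) time whether F(a,b,c)=0 for some b∈B.

Similarly, in O(n log n) total time we can check whether any F(a,b,·) or F(·,·,c) is identically zero. If so, accept.

Let Δ=deg F, and let ρ_k(a,b) be the k-th real root of F(a,b,·). Set ρ₀=−∞, and give missing roots the value +∞. Take d from Lemma 13 for all comparisons between ρ_{k′}(a′,b′) and ρ_k(a,b), where 0≤k,k′≤Δ+1. We view these as predicates of (a,a′) and (b,b′). Put

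g=⌊n^{1/(30d+30)}⌋ and D=g^{3d+3}.

Take γ≤1/2 from the thin-product theorem with q=1/(6d+6), and put m=⌊g^{γ/3}⌋.

Divide A and B into consecutive blocks of size g, padding the last blocks by repetition. Divide each A-block into m² nearly equal groups. A *cell* is the bounding box of a product of two blocks. For each c, the curve F(x,y,c)=0 meets O(n/g) cells, and they can be found in O(n/g) time [BC+].

*Preprocessing.* For each group index J and each k, define a matrix on A×B. Its (a,b) entry counts the real roots of the polynomials F(a′,b′,·) that are less than ρ_k(a,b). Here a′ ranges over group J of a's block, and b′ ranges over b's block. Define a second matrix in the same way with "at most" in place of "less than".

These O(m²) matrices are sums of O(g²) predicate matrices in total. Apply Lemma 13 with r=g^{3d}. All sparse parts together have O(n²/g) entries, which we add up and store in search trees.

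The remaining part of each matrix is a thin product, whose inner dimension we pad to D. Preprocessing these products costs O(m²n²/g^γ)=O(n²/m). Any entry of any of the matrices is then available in O(√g+log n) time.

In each cell, also sample ⌈g²/m⌉ random pairs and sort their roots. This takes O((n²/m) log n) time.

*Queries.* For each c and each cell that its curve meets, locate c among the sampled roots. Accept if c equals one of them. Otherwise, let ρ⁻<c<ρ⁺ be its two neighbors, allowing ±∞.

The expected number of pairs in the cell with a root in (ρ⁻,ρ⁺) is O(m). To see this, order the pairs by their nearest root on one side of c. Only pairs preceding the first sampled pair contribute on that side.

Two matrix entries per group tell us which groups have a root in this interval. For each such group, run the binary search in B for each of its O(g/m²) elements a. Every solution in the cell is found this way. The expected cost of a query is

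O(m²(√g+log n) + (g/m) log n) = O((g/m) log n).

There are O(n²/g) queries. The total expected time is O((n²/m) log n), and m is at least a fixed positive power of n for large n. ∎
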